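\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\sect}{\operatorname{sec}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}

\title[Semiprojectivity without the local lifting property]{A semiprojective $C^*$-algebra \\ without the local lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05; Secondary 46L80, 46L85, 20E42}

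\begin{document}

\begin{abstract}
We construct semiprojective $C^*$-algebras from finite quotients of Bruhat--Tits buildings. One of them fails the local lifting property, and its Ext semigroup is not a group. Another one has a $K_0$-group of infinite rank. We also obtain a finitely generated $C^*$-algebra which is $\ell$-open but not semiprojective, which disproves a conjecture of Blackadar. The proofs combine an approximate intertwining of lifts with a procedure for correcting relations on high-dimensional expanders.
\end{abstract}

\maketitle

\section{Introduction}

Semiprojectivity is the non-commutative counterpart of being an absolute neighborhood retract. The familiar examples are either nuclear or close to free, and they suggest three general statements. First, projective $C^*$-algebras have the lifting property for completely positive maps (see \cite{Cou20}), and so do the separable nuclear ones. This property and semiprojectivity also share permanence results (\cite{ES24}). One may therefore expect that every semiprojective $C^*$-algebra has the lifting property, or at least its local version from \cite{Kir93}. Second, a compact absolute neighborhood retract has finitely generated $K$-theory. The same holds for semiprojective Kirchberg algebras in the UCT class (\cite{Bla04}, with the converse in \cite{End15}) and, more generally, for nuclear semiprojective algebras in that class (\cite[Section 3]{Dad09}). One may expect it for all semiprojective algebras. Third, Blackadar showed that semiprojective algebras are $\ell$-open, meaning that the liftable homomorphisms into any quotient form an open set. He conjectured that the converse holds, at least for finitely generated algebras (\cite[Section 6]{Bla16}). Oyetunbi and Tikuisis confirmed this in the unital commutative case (\cite{OT23}).

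To our knowledge, all three statements were undecided. We show that they are false. There is a semiprojective $C^*$-algebra which fails the local lifting property and even has a non-invertible extension by the compact operators (Theorem \ref{thm llp}). There is one whose $K_0$-group has infinite rank (Theorem \ref{thm K}). Finally, there is an $\ell$-open $C^*$-algebra which is not even weakly semiprojective (Theorem \ref{thm open}). All these algebras are unital and finitely generated, and they come from a single construction, Theorem \ref{thm main}.

Our starting point is the method by which Enders produced semiprojective subhomogeneous $C^*$-algebras in \cite{End14}. There, the identity map is approximated by deformation retractions onto one-dimensional NCCW complexes. A lift found at one stage is replaced by a nearby lift at the next stage, and these lifts converge (\cite[Lemma 3.2.3, Corollary 5.2.1]{End14}). We use this intertwining with semiprojective endomorphisms in place of the retractions. The task then becomes to deform a solution of finitely many norm inequalities into a strict solution. The main difficulty is to find inequalities which allow this and which still force infinitely many independent spectral gaps, as property (T) does. Ours describe almost flat bundles over a quotient of a building of large dimension. Two features make them correctable. The errors are measured in a norm between the row and the column norm, which is much weaker than the supremum norm, and the correction may use additional dimensions.

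Several other ideas are borrowed. The criterion in section \ref{section small} is an analogue of Hanner's domination theorem (\cite{Han51}). For related uses of quasicentral approximate units in lifting problems see \cite{LS12}, \cite{CS23} and \cite{Shu}. The handling of infinitely many isometries follows Blackadar's treatment of $\mathcal{O}_\infty$ in \cite{Bla04}. The norm for the errors is the one studied by Pisier and Haagerup (\cite{Pis95}), and Lemma \ref{lemma split} is a weak form of their interpolation theorem. Deriving global gaps from expansion in links is Garland's method (\cite{Gar73}, \cite{Zuk03}, \cite{DK17}). Section \ref{section links} is inspired by the dilation of Gowers and Hatami (\cite{GH17}) and by Gromov's cones in spherical buildings (\cite{Gro10}). The non-invertible extension is modeled on Wassermann's (\cite{Was91}).\\

\noindent
The text is arranged in the following way. Section \ref{section prelim} collects facts on lifting properties, expanding complexes and standard forms. Section \ref{section constructions} contains the intertwining argument and turns it into a criterion for algebras given by norm inequalities.

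Section \ref{section kernels} studies operator-valued kernels on expanding complexes. As the expansion improves, these kernels form a Banach $^*$-algebra in which approximate relations can be corrected by functional calculus. In \ref{section representatives} and \ref{section links} we show how to return from this algebra to actual kernels with sharp norm bounds.

In section \ref{section main} we define our $C^*$-algebras and prove that they are semiprojective. The three counterexamples are derived in \ref{section applications}.

\section{Preliminaries}\label{section prelim}

\subsection{Lifting properties}

\begin{definition}[\cite{Bla85}, \cite{Bla16}]
Let $A$ and $A'$ be separable $C^*$-algebras. A $^*$-homomorphism $\theta\colon A\to A'$ is semiprojective if the following holds: whenever $J_1\subseteq J_2\subseteq\cdots$ are ideals in a $C^*$-algebra $D$, $J=\overline{\bigcup_m J_m}$ and $\varphi\colon A'\to D/J$ is a $^*$-homomorphism, $\varphi\circ\theta$ lifts to a $^*$-homomorphism $A\to D/J_m$ for some $m$. The algebra $A$ is semiprojective if $\id_A$ is. It is weakly semiprojective if such lifts exist up to any given tolerance on any given finite set.

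The algebra $A$ is $\ell$-open if, for every quotient $D/J$, the $^*$-homomorphisms $A\to D/J$ which lift to $D$ form an open set in the point-norm topology.
\end{definition}

\begin{theorem}[{\cite[Corollary 4.3, Theorem 5.1]{Bla16}}]\label{thm Bla}
Let $A$ be semiprojective.
\begin{enumerate}
\item There are a finite set $F\subset A$ and $\delta>0$ such that any two $^*$-homomorphisms from $A$ to a $C^*$-algebra which are $\delta$-close on $F$ are homotopic.
\item Every homotopy of $^*$-homomorphisms $A\to D/J$ lifts to a homotopy which starts at any given lift of its initial point.
\end{enumerate}
\end{theorem}

A unital $C^*$-algebra has the local lifting property if every unital completely positive (u.c.p.) map from it to a quotient of a unital $C^*$-algebra has u.c.p.\ lifts on all finite-dimensional operator subsystems. If $A$ is separable and unital and $\operatorname{Ext}(A)$ is a group, then every unital $^*$-homomorphism from $A$ to the Calkin algebra has a u.c.p.\ lift. For injective maps this is in \cite{Arv77}. In general one adds a trivial extension and compresses.

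\subsection{Expanding complexes}

By a \emph{complex} we mean a finite simplicial complex $X$ whose vertices have types in $\Z/n$, such that every maximal simplex contains exactly one vertex of each type. Maximal simplices are called chambers. Unless stated otherwise, $\E$ refers to the following experiment: choose a chamber $C$ uniformly, and then choose vertices $v,w,l,\dots$ of $C$ uniformly and independently. Conditioning on a simplex $\tau$ means conditioning on $C\supseteq\tau$.

\begin{definition}
A complex is a $\lambda$-expander if, for every non-empty simplex $\tau$ and every function $f$ from the vertices to a Hilbert space,
\begin{equation}\label{eq exp}
\E\Big[\big\|\E[f(v)\mid C]-\E[f(v)\mid\tau]\big\|^2\Bigm|\tau\Big]\leq\lambda^2\,\E\big[\|f(v)\|^2\bigm|\tau\big].
\end{equation}
\end{definition}

Testing on vectors shows that \eqref{eq exp} also holds as an operator inequality for functions with values in a $C^*$-algebra, with $x^*x$ in place of $\|x\|^2$. The same applies to the next lemma.

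\begin{lemma}\label{lemma grassmann}
Let $V\subset V'$ be a uniformly random nested pair of subspaces of $\F_q^d$ of given dimensions $a<a'$. For Hilbert space valued $f$ we have
\[\E\big\|\E[f(V')\mid V]-\E f(V')\big\|^2\leq\tfrac{2}{q}\,\E\|f(V')\|^2.\]
Moreover, if $a+b\leq d$, then $V$ meets a fixed $b$-dimensional subspace non-trivially with probability at most $1/(q-1)$.
\end{lemma}

\begin{proof}
Write $[k]=(q^k-1)/(q-1)$. For the first claim we may assume $0<a<a'<d$. We may also assume $a'=a+1$, since the conditional expectation factors through that dimension. The walk which goes from $V$ up to $V'$ and down again stays put with probability $1/[a+1]\leq1/q$. Otherwise it takes a step in the Grassmann graph. That graph has the eigenvalues $q^{j+1}[a-j][d-a-j]-[j]$ (\cite[Theorem 9.3.3]{BCN89}), and for $j\geq1$ these are at most $1/q$ times the valency. So the second eigenvalue of the walk is at most $2/q$, as required. For the second claim, the expected number of common lines is $[a][b]/[d]\leq1/(q-1)$.
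\end{proof}

We call $X$ an \emph{$(n,q)$-complex} if the link of every vertex $o$ can be identified with the flag complex of proper non-zero subspaces of $\F_q^n$ in such a way that subspaces of dimension $d$ have type $\operatorname{type}(o)+d$. We write $X^\star$ for the disjoint union of the closed stars of all vertices of $X$. A random chamber of $X^\star$ is a random chamber $C$ of $X$ together with a random vertex $o\in C$.

\begin{lemma}\label{lemma expander}
If $X$ is an $(n,q)$-complex, then $X$ and $X^\star$ are $\lambda$-expanders with $\lambda^2=1/n+\sqrt{2/q}$.
\end{lemma}

\begin{proof}
Seen from a vertex of $\tau$, a random chamber containing $\tau$ is a random complete flag refining a given flag. Let $v_i$ be its vertex of type $i$ and put $f_i=f(v_i)-\E f(v_i)$. For $i\neq j$, the vertices $v_i,v_j$ are either independent or form a uniformly random nested pair in a subquotient of $\F_q^n$. Hence $|\E\langle f_i,f_j\rangle|\leq\sqrt{2/q}\,\|f_i\|_2\|f_j\|_2$. Expanding $\E\|\frac1n\sum_if_i\|^2$ gives \eqref{eq exp}. For a simplex $\tau$ in the star of $o$, apply this to $\tau\cup\{o\}$.
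\end{proof}

\begin{proposition}\label{prop lattice}
For every $n\geq3$ and every prime $q\equiv1\bmod4$ there is a connected $(n,q)$-complex whose fundamental group is an infinite subgroup $\Gamma$ of $SU(n)$.
\end{proposition}

\begin{proof}
The special unitary group of the standard hermitian form over $\mathbb{Q}(i)$ is compact over $\mathbb{R}$ and isomorphic to $SL_n$ over $\mathbb{Q}_q$. By reduction theory (\cite{Bor63}), the group $SU(n)\cap\M_n(\Z[i,1/q])$ is therefore a cocompact lattice in $SL_n(\mathbb{Q}_q)$. In particular it is infinite. It acts properly and cocompactly on the Bruhat--Tits building, preserving types. The building is contractible and has links of the required form. Only finitely many conjugacy classes of the lattice move some vertex by a distance of at most $3$. Let $\Gamma$ be a principal congruence subgroup which avoids the non-trivial ones. The quotient of the building by $\Gamma$ is a finite simplicial complex with the same links.
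\end{proof}

A \emph{local system} on a complex assigns unitaries $\omega(v,w)$ on a fixed Hilbert space to pairs of vertices of a common chamber, such that $\omega(v,l)\omega(l,w)=\omega(v,w)$ within each chamber. A function $f$ on the vertices is flat if $f(v)=\omega(v,w)f(w)$ for all such pairs. If $X$ is connected, we fix a spanning tree. Then every unitary representation of $\pi_1(X)$ defines a local system, which we denote by the same letter. Its flat functions are the constant functions whose value is an invariant vector.

\subsection{Standard forms}\label{section standard}

For a $C^*$-algebra $B$, let $(H,J,H_+)$ be the standard form of $B^{**}$ (\cite{Haa75}, \cite[Chapter IX]{Tak03}). The cone $H_+$ is self-dual and pointwise fixed by $J$, and every positive functional on $B$ is given by a unique vector in it. We write
\[b\cdot h=bJbJh.\]
This operation preserves $H_+$ and satisfies $(bb')\cdot h=b\cdot(b'\cdot h)$. For $h,k\in H_+$, the function $b\mapsto\langle b\cdot h,k\rangle$ is a positive semidefinite quadratic form, and hence convex. Furthermore,
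\begin{equation}\label{eq cone}
\langle b\cdot h,k\rangle=\langle h,b^*\cdot k\rangle=\langle Jbh,b^*k\rangle\leq\|bh\|\,\|b^*k\|.
\end{equation}
For a projection $p\in B^{**}$, the standard form of $pB^{**}p$ lives on $p\cdot H$ and has the cone $p\cdot H_+$.

\section{Constructions for semiprojective $C^*$-algebras}\label{section constructions}

\subsection{Small homotopies}\label{section small}

The following is the intertwining argument of \cite[Lemma 3.2.3]{End14}. The passage from one lift to the next, which is supplied there by weak conditional projectivity, here comes from a homotopy.

\begin{lemma}\label{lemma small}
Let $A$ be separable. Assume that for every finite set $F\subset A$ and every $\epsilon>0$ there is a homotopy of endomorphisms from $\id_A$ to a semiprojective $^*$-homomorphism which moves the elements of $F$ by less than $\epsilon$ at all times. Then $A$ is semiprojective.
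\end{lemma}

\begin{proof}
Choose increasing finite sets $F_j$ with dense union. Let $(\theta_j^t)_{t\in[0,1]}$ be a homotopy for $F_j$ and $2^{-j}$, with $\theta_j^0=\id_A$ and $\theta_j:=\theta_j^1$ semiprojective. Let $\varphi\colon A\to D/J$ be a lifting problem. After replacing $D$ by some $D/J_m$, there is a lift $\psi_1\colon A\to D$ of $\varphi\circ\theta_1$. Passing to a subalgebra, we may assume that $D$ is separable. Given a lift $\psi_j\colon A\to D$ of $\varphi\circ\theta_j$, we will find a lift $\psi_{j+1}\colon A\to D$ of $\varphi\circ\theta_{j+1}$ which is $2^{2-j}$-close to $\psi_j$ on $F_j$. The pointwise limit of the $\psi_j$ then lifts $\varphi$.

Consider $E=D+\ell^\infty(J)\subseteq\ell^\infty(D)$ and a quasicentral approximate unit $(e_i)$ of $J$. Modulo $c_0(J)$, the sequence $h=(1-e_i)_i$ commutes with $D$ and annihilates $J$. So $g\otimes d\mapsto g(h)d$ defines a $^*$-homomorphism
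\[\kappa\colon C([0,1],D)/C_0((0,1],J)\to E/c_0(J).\]
Its domain is the algebra of pairs $(d,f)\in D\oplus C([0,1],D/J)$ with $f(0)=d+J$, and the image of $\kappa(d,f)$ in $D/J$ is $f(1)$. Therefore
\[\Psi(a)=\kappa\big(\psi_j(a),\,t\mapsto\varphi(\theta_j^{1-t}(a))\big)\]
is a $^*$-homomorphism which lifts $\varphi$ and is $2^{1-j}$-close to $\psi_j$ on $F_j$. As $\theta_{j+1}$ is semiprojective, $\Psi\circ\theta_{j+1}$ lifts to the quotient of $E$ by finitely many coordinates of $c_0(J)$. Evaluating this lift at a sufficiently late coordinate gives $\psi_{j+1}$.
\end{proof}

\subsection{Relations with spare room}

Let $\cR$ be a finite set of inequalities $\|P(y)\|\leq c_P$ in the variables $y=(y_1,\dots,y_g)$. Here each $P$ is a matrix of non-commutative $^*$-polynomials without constant term, and $c_P>0$. We assume that $\cR$ bounds the norm of each variable. A solution is \emph{strict} if all inequalities are strict.

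\begin{definition}
We denote by $A(\cR)$ the universal unital $C^*$-algebra generated by a solution $y$ of $\cR$ and by isometries $s_1,s_2,\dots$ with orthogonal ranges, subject to $y_is_k=s_k^*y_i=0$ for all $i,k$.
\end{definition}

This algebra is finitely generated, since $s_k=2^k(s_2^ks_1)^*x$ for $x=\sum_k2^{-k}s_2^ks_1s_k$.

\begin{proposition}\label{prop room}
Let $B=C^*(y)\subseteq A(\cR)$. Assume that for some $d$ there is a continuous path $y(t)$, $0\leq t\leq t_0$, of solutions of $\cR$ in $\M_{1+d}(B)$ such that $y(0)=y\oplus0$ and $y(t)$ is strict for $t>0$. Then $A(\cR)$ is semiprojective.
\end{proposition}

\begin{proof}
Fix $K\geq2$ and $0<t_1\leq t_0$, and put $K'=K+d+1$. We deform the identity in three steps, keeping $s_1,\dots,s_K$ fixed.

First we move $s_k$ to $s_{k+1}$ for all $k>K$, by rotating $s_{K+m}$ into $s_{K+m+1}$ during the time interval $[\frac1{m+1},\frac1m]$. This is point-norm continuous. Repeating the procedure, we move $s_k$ to $s_{k+d+1}$ for all $k>K$. Second, we rotate $s_{k+d+1}$ into $s_{K'}s_2^ks_1$, simultaneously for all $k>K$. This is possible because all these isometries have orthogonal ranges. Third, let $x_0=1$ and $x_i=s_{K+i}$ for $1\leq i\leq d$. Then $\iota((b_{ij}))=\sum x_ib_{ij}x_j^*$ is a $^*$-homomorphism $\M_{1+d}(B)\to A(\cR)$ whose image annihilates $s_1,\dots,s_K$ and $s_{K'}$. So we can move $y$ along $\iota(y(t))$, $0\leq t\leq t_1$. Let $\theta$ be the resulting endomorphism. For large $K$ and small $t_1$, the whole homotopy moves a given finite set arbitrarily little.

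By Lemma \ref{lemma small} it remains to see that $\theta$ is semiprojective. Let $\varphi\colon A(\cR)\to D/J$ be a lifting problem. Cuntz--Toeplitz algebras are semiprojective (\cite{Bla85}). Hence we can lift $\varphi(1)$ to a projection $p$ in some $D/J_m$, and $\varphi(s_1),\dots,\varphi(s_K),\varphi(s_{K'})$ to isometries $\tilde s_k$ in the corner of $p$ with orthogonal ranges. Lift $\varphi(\theta(y))$ to a tuple $\tilde y$ in the corner of $p-\sum\tilde s_k\tilde s_k^*$. Since $\varphi(\theta(y))$ is a strict solution, $\tilde y$ is a solution once $m$ is large enough. Sending $s_k$ to $\tilde s_{K'}\tilde s_2^k\tilde s_1$ for $k>K$ now defines a lift of $\varphi\circ\theta$.
\end{proof}

\subsection{Ideals generated by projections}

Part (2) of the next lemma is well known.

\begin{lemma}\label{lemma quotient}
Let $A$ be semiprojective and let $I$ be the ideal generated by the entries of a sequence of projections $p_1,p_2,\dots$ in matrix algebras over $A$.
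\begin{enumerate}
\item $A/I$ is $\ell$-open.
\item If finitely many of the $p_j$ generate $I$, then $A/I$ is semiprojective.
\item If $A/I$ is weakly semiprojective, then finitely many of the $p_j$ generate $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whether a $^*$-homomorphism on $A$ vanishes on $I$ depends only on its homotopy class. Consider a map $A/I\to D/J$ close to a liftable one. By Theorem \ref{thm Bla}, its composition with $A\to A/I$ has a lift which is homotopic to a map vanishing on $I$. This proves (1). For (2), take a partial lift on $A$. A projection which vanishes modulo $J$ vanishes modulo some $J_m$.

For (3), let $I_m$ be generated by $p_1,\dots,p_m$ and take an approximate lift $A/I\to A/I_m$ of the identity. After increasing $m$, the composition $A\to A/I\to A/I_m$ is close to the quotient map on the set $F$ of Theorem \ref{thm Bla}. The two maps are then homotopic, and so $I=I_m$.
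\end{proof}

\section{Kernels on expanding complexes}\label{section kernels}

\subsection{Norms for kernels}

Let $X$ be a complex and $B$ a $C^*$-algebra. A \emph{chamber kernel} is a family $Y(C;v,w)\in B$, indexed by the chambers $C$ and the vertices $v,w\in C$. With
\[YZ(C;v,w)=\frac1n\sum_{l\in C}Y(C;v,l)Z(C;l,w),\qquad Y^*(C;v,w)=Y(C;w,v)^*,\]
the chamber kernels form a $C^*$-algebra isomorphic to $\bigoplus_C\M_n(B)$. Its norm is written $\|Y\|$. A \emph{kernel} is a chamber kernel which does not depend on $C$. We put
\[\av(Y)(v,w)=\E[Y(C;v,w)\mid v,w],\qquad y\bullet z=\av(yz).\]
For a finite-dimensional local system $\omega$ we let $(Y\otimes\omega)(C;v,w)=Y(C;v,w)\otimes\omega(v,w)$. This operation respects both products and the involution. We will use the norms
\begin{gather*}
|Y|_\infty=\max\|Y(C;v,w)\|,\\
|Y|_\col=\max_w\big\|\E[Y(C;v,w)^*Y(C;v,w)\mid w]\big\|^{1/2},\qquad|Y|_\row=|Y^*|_\col.
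\end{gather*}
They are unchanged by tensoring with $\omega$, and $\|Y\|\leq|Y|_\infty$ and $|YZ|_\col\leq\|Y\|\,|Z|_\col$.

\begin{definition}
With the notation of \ref{section standard}, let
\[\nu_0(Y)^2=\sup_{h,k}\ \E\,\langle Y(C;v,w)\cdot h_w,k_v\rangle,\]
where $h$ and $k$ run over the functions from the vertices to $H_+$ with $\E\|h_v\|^2\leq1$ and $\E\|k_v\|^2\leq1$. Let $\nu(Y)=\sup_\omega\nu_0(Y\otimes\omega)$, where $\omega$ runs over all finite-dimensional local systems.
\end{definition}

By \ref{section standard}, $\nu$ is a seminorm with $\nu(Y^*)=\nu(Y)$ and $\nu(Y\otimes\omega)\leq\nu(Y)$. It does not change when $B$ is embedded as a corner of $\M_d(B)$. From \eqref{eq cone} and the Cauchy--Schwarz inequality we get
\begin{equation}\label{eq rc}
\nu(Y)^2\leq|Y|_\row\,|Y|_\col.
\end{equation}
The following operations are contractive for $\nu$ and for the three norms $|\cdot|$: applying $\av$, replacing some of the values of $Y$ by zero, and multiplying on either side by a fixed contraction in the multiplier algebra of $B$. The next lemma is a partial converse to \eqref{eq rc}.

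\begin{lemma}\label{lemma split}
For every kernel $y$ and every $c>0$ there are kernels $a,b$ with
\[y=a+b,\qquad|a|_\col\leq2c\,\nu(y),\qquad|b|_\row\leq2c^{-1}\nu(y).\]
\end{lemma}

\begin{proof}
Consider the norm $\inf\{\max(c^{-1}|a|_\col,c|b|_\row):x=a+b\}$ on kernels $x$. By the Hahn--Banach theorem, it suffices to show $|f(y)|^2\leq3\nu_0(y)^2$ for every functional $f$ with $|f(x)|\leq c^{-1}|x|_\col$ and $|f(x)|\leq c|x|_\row$.

Both $|\cdot|_\col$ and $|\cdot|_\row$ are Hilbert module norms over the algebra of $B$-valued functions on the vertices. A contractive functional on a Hilbert module is dominated by $x\mapsto\phi(\langle x,x\rangle)^{1/2}$ for a positive contractive functional $\phi$, as one sees by extending it to the linking algebra. Adding up the two functionals so obtained, we find positive functionals $\phi_v$ on $B$ with $\E\|\phi_v\|\leq3$ whose vectors $h_v\in H_+$ satisfy
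\[|f(x)|^2\leq c^{-2}\,\E\|x(v,w)h_w\|^2,\qquad|f(x)|^2\leq c^2\,\E\|x(v,w)^*h_v\|^2.\]
Here we have added a small multiple of $\sum_w\phi_w$ to each $\phi_v$, so that all of them have the same support $p\in B^{**}$. The inequalities extend to $B^{**}$-valued kernels and show $f(x)=f(pxp)$.

Each $h_v$ is cyclic and separating for $pB^{**}p$ on $p\cdot H$. Let $\Delta$ be the direct sum of the relative modular operators given by $J\Delta_{v,w}^{1/2}xh_w=x^*h_v$. It acts on the $L^2$-space of $p\cdot H$-valued functions of $(v,w)$. The vectors $\xi_x=(x(v,w)h_w)_{v,w}$ with $x=pxp$ form a core for $\Delta^{1/2}$. By the first inequality, $f(x)=\langle\xi_x,\zeta\rangle$ with $\|\zeta\|\leq c^{-1}$. By the second, $\zeta$ lies in the domain of $\Delta^{-1/2}$ and $\|\Delta^{-1/2}\zeta\|\leq c$. Thus $\|\Delta^{-1/4}\zeta\|\leq1$, and for $x=pyp$ we obtain
\[|f(y)|^2\leq\langle\Delta^{1/2}\xi_x,\xi_x\rangle=\E\langle y(v,w)\cdot h_w,h_v\rangle\leq3\nu_0(y)^2.\qedhere\]
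\end{proof}

\subsection{A Banach algebra of kernels}

\begin{lemma}\label{lemma mult}
On a $\lambda$-expander, let $y,z$ be kernels and $Y$ a chamber kernel. Then
\begin{enumerate}
\item $|yz-y\bullet z|_\col\leq\lambda|y|_\infty|z|_\infty$,
\item $\nu(yY)^2\leq\nu(y)^2\nu(Y)^2+\lambda|y|_\infty^2|Y|_\infty^2$, and likewise for $Yy$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply \eqref{eq exp} with $\tau=\{v,w\}$ to $l\mapsto y(v,l)z(l,w)$, and average over $v$. It suffices to prove (2) for $yY$ and for $\nu_0$. By convexity and \eqref{eq cone},
\[\E\langle yY(C;v,w)\cdot h_w,k_v\rangle\leq\E\langle Y(C;l,w)\cdot h_w,k'(C,l)\rangle,\]
where $k'(C,l)=\frac1n\sum_{v\in C}y(v,l)^*\cdot k_v$. Put $k''_l=\E[k'(C,l)\mid l]\in H_+$. By \eqref{eq exp} with $\tau=\{l\}$, the $L^2$-norm of $k'-k''$ is at most $\lambda|y|_\infty^2$. Moreover,
\[\|k''\|_2^2=\E\langle y(v,l)\cdot k_l'',k_v\rangle\leq\nu_0(y)^2\|k''\|_2.\]
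Replacing $k'$ by $k''$ gives the claim.
\end{proof}

From now on we fix a sequence of $\lambda_m$-expanders $X_m$ with $\lambda_m\to0$ and a sequence of $C^*$-algebras $B_m$. In the rest of this section, (chamber) kernels are \emph{sequences} of (chamber) kernels which are bounded for $|\cdot|_\infty$. The index $m$ is suppressed. For such a sequence, $\nu$ denotes the limit superior over $m$, and all other norms denote the supremum. We write $Y\approx Z$ if $\nu(Y-Z)=0$. By \eqref{eq rc}, this holds whenever the column norms or the row norms of the differences tend to zero.

Let $\cA$ be the $^*$-algebra of chamber kernels generated by the kernels. By Lemma \ref{lemma mult}(2), the relation $\approx$ is preserved under multiplication by elements of $\cA$. By part (1) and induction, every $Y\in\cA$ is equivalent to a kernel, and hence $Y\approx\av(Y)$. Using (2) again, $\nu$ is submultiplicative on $\cA$.

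\begin{definition}
The Banach $^*$-algebra $\fA=\fA(B)$ is the Hausdorff completion of $\cA$ with respect to $\nu$. The class of $Y$ is written $[Y]$, and $\spr$ denotes the spectral radius in $\fA$.
\end{definition}

The classes of kernels are dense in $\fA$, and $[y\bullet z]=[y][z]$. A sequence $\omega$ of local systems of any finite dimensions $d$ induces a contractive $^*$-homomorphism $T_\omega\colon\fA(B)\to\fA(B\otimes\M_d)$ by $[Y]\mapsto[Y\otimes\omega]$.

\subsection{Representatives with norm bounds}\label{section representatives}

\begin{lemma}\label{lemma cut}
Let $Y\in\cA$ with $\spr([YY^*])<\gamma^2$. There are polynomials $Q$ in $YY^*$ with $\|Q\|\leq1$ and $\|QY\|\leq\gamma$ such that $[Q]$ is arbitrarily close to $1$ in the unitization of $\fA$.
\end{lemma}

\begin{proof}
The entire functions $f_k(\mu)=\exp(-(\mu/\gamma^2)^k)$ satisfy $0\leq f_k(\mu)\leq1$ and $\mu f_k(\mu)^2\leq\gamma^2$ for $\mu\geq0$. By the spectral radius formula, $f_k([YY^*])\to1$. Take a Taylor polynomial of high degree of $(1-\delta)f_k$, with $k$ large and $\delta$ small.
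\end{proof}

\begin{definition}
An element $p\in\fA$ is $\gamma$-bounded if $\spr(p^*p)\leq1$ and $p=b[y]$ for a kernel $y$ with $|y|_\col\leq1$ and some $b\in\fA$ with $\spr(b^*b)<\gamma^2$.
\end{definition}

\begin{proposition}\label{prop rep}
Let $p_i\in\fA$ be $\gamma_i$-bounded for $i=1,2$. Then $p_1^*p_2$ is a limit of classes of kernels $x$ with
\[|x|_\row\leq\gamma_1,\qquad|x|_\col\leq\gamma_2,\qquad|x|_\infty\leq\gamma_1\gamma_2.\]
\end{proposition}

\begin{proof}
Let $p=b[y]$ be $\gamma$-bounded. We first find $W\in\cA$ with $\|W\|\leq\gamma$, $\|Wy\|\leq1$ and $[W]$ arbitrarily close to $b$. Take $W_0\in\cA$ with $[W_0]$ close to $(1-\delta)b$. Since the spectral radius is upper semicontinuous, we have $\spr([W_0W_0^*])<\gamma^2$ and $\spr([W_0y][W_0y]^*)<1$, and these inequalities survive small perturbations. Apply Lemma \ref{lemma cut} to $W_0$ to get $Q_1$, then to $Q_1W_0y$ to get $Q_2$, and put $W=Q_2Q_1W_0$.

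Next we bound the columns of $y$ in every single chamber. Let
\[D(C,w)=\frac1n\sum_{v\in C}y(v,w)^*y(v,w),\qquad D_0(w)=\E[D(C,w)\mid w]\leq1.\]
By \eqref{eq exp}, $\E[(D-D_0)^2\mid w]$ tends to zero in norm, uniformly in $w$. Since $D^k-D_0^k=\sum_jD^j(D-D_0)D_0^{k-1-j}$ and $D_0$ depends only on $w$, the same holds for $f(D)-f(D_0)$ in place of $D-D_0$ if $f$ is a real polynomial. Hence it holds for every continuous real $f$. Take $f(\mu)=\min(1,\mu^{-1/2})$, so that $f(D_0)=1$, and put
\[y'(C;v,w)=y(v,w)f(D(C,w)),\qquad Y=Wy'.\]
Then $\|Y\|\leq1$, the column norms of $Y-Wy$ tend to zero, and
\[\Big\|\frac1n\sum_{v\in C}Y(C;v,w)^*Y(C;v,w)\Big\|\leq\gamma^2\quad\text{for all }C\text{ and }w.\]

Do this for $p_1$ and $p_2$. The chamber kernel $Y_1^*Y_2$ satisfies the three required bounds, and therefore so does $x=\av(Y_1^*Y_2)$. Finally,
\[Y_1^*Y_2-(W_1y_1)^*W_2y_2=Y_1^*(Y_2-W_2y_2)+(Y_1-W_1y_1)^*W_2y_2\approx0.\]
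So $[x]=[W_1y_1]^*[W_2y_2]$, which is close to $p_1^*p_2$.
\end{proof}

\subsection{Factorization through links}\label{section links}

We now assume that $X_m$ is an $(n_m,q_m)$-complex, where $n_m,q_m\to\infty$ and $6$ divides $n_m$. Divide $\Z/n$ into six consecutive intervals of equal length. Let $\sect(v)\in\Z/6$ be the number of the interval which contains the type of $v$. A chamber kernel has \emph{degree} $k$ if it vanishes unless $\sect(v)=\sect(w)+k$. Degrees add under both products, and the projections onto the homogeneous parts extend to contractions of $\fA$.

The point of the next proposition is that the bound for $g$ does not depend on the row and column norms of $Z$.

\begin{proposition}\label{prop link}
Let $Z\in\cA$ have degree $4$ and $\|Z\|\leq1$. Then there is a kernel $g$ of degree $-1$, with values in the columns of some length $d_m$ over $B_m$, such that $|g|_\row\leq5/2$ and $g^*\bullet g\approx(Z^*Z)^2$.
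\end{proposition}

\begin{proof}
Put $M=|Z|_\infty$ and $z_o(v,w)=\E[Z(C;v,w)\mid o,v,w]$. So $z$ is the kernel $\av(Z)$, computed on $X^\star$. We fix $o$ and identify its neighbors with subspaces of $\F_q^n$. Call a neighbor \emph{low} if it lies in sector $\sect(o)+1$, and \emph{high} if it lies in sector $\sect(o)+5$. Low subspaces have dimension less than $n/3$ and high subspaces have dimension greater than $2n/3$. A random low or high subspace is always chosen by first choosing its type uniformly in its sector, and then choosing the subspace uniformly under the stated constraints. Let $\mu$ be the law of an unconstrained random low subspace. For low $l,w$ let
\[k(l,w)=\E_{r\supseteq l+w}\ z_o(r,l)^*z_o(r,w),\]
where $r$ is a random high subspace. Define $g(o,w)$ to be the column $\frac16(\mu(l)^{1/2}k(l,w))_l$ if $w$ is low, and zero otherwise. We pad these columns with zeros to a common length. Then $g$ has degree $-1$ and $|g|_\infty\leq M^2$.

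\emph{The row norm.} Represent $B$ faithfully on a Hilbert space, and let $K$ be the integral operator with kernel $k$ on the vector-valued space $L^2(\mu)$. Then
\[\big\|\E[g(o,w)g(o,w)^*\mid o]\big\|=6^{-3}\|K\|^2.\]
Define an operator $\Theta$ from functions of a random low subspace to functions of a random high subspace by
\[\langle\Theta f,f'\rangle=\E\big[\langle Z(C;r,w)f(w),f'(r)\rangle\bigm|o,\ w\text{ low},\ r\text{ high}\big].\]
Since $\|Z\|\leq1$ and each sector contains a sixth of every chamber, $\|\Theta\|\leq6$. Both $\langle Kf,f'\rangle$ and $\langle\Theta f,\Theta f'\rangle$ are averages of $\langle z_o(r,w)f(w),z_o(r,l)f'(l)\rangle$. In the first case $l,w$ are independent and $r\supseteq l+w$. In the second case $r$ is chosen first and $l,w\subseteq r$ are independent. The two laws are $GL_n(\F_q)$-invariant and give the dimensions the same distribution. For fixed dimensions, the triples with $l\cap w=0$ form one orbit, which has probability at least $1-1/(q-1)$ under both laws by Lemma \ref{lemma grassmann}. Hence the $l$- and $w$-marginals of the absolute difference of the two laws are at most $4\mu/(q-1)$. The Cauchy--Schwarz inequality gives $\|K-\Theta^*\Theta\|\leq4M^2/(q-1)$. So the row norm of $g$ is at most $\sqrt6+o(1)$. We replace $g$ by zero for finitely many $m$ to obtain $|g|_\row\leq5/2$.

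\emph{The product.} For nested low subspaces $i,j$ put
\[F_o(i,j)=36\,g(o,i)^*g(o,j)=\E_{l\sim\mu}\,k(l,i)^*k(l,j).\]
Extended by zero, $F$ is a kernel on $X^\star$. Explicitly, $F_o(i,j)$ is the average of
\begin{equation}\label{eq word}
z_o(r,i)^*\,z_o(r,l)\,z_o(r',l)^*\,z_o(r',j)
\end{equation}
over a low $l$ and independent high $r\supseteq l+i$ and $r'\supseteq l+j$. We change the law of $(l,r,r')$ three times without changing the class of $F$ modulo $\approx$. Let $S=l+i+j$, which has dimension less than $2n/3$.

(a) \emph{We may require $r,r'\supseteq S$.} Fix $o,l,j$ and let $i$ be random. Given its dimension, $S$ is uniformly distributed among the subspaces containing $l+j$, because the stabilizer of $l$ and $j$ acts transitively on them. Apply Lemma \ref{lemma grassmann} in $\F_q^n/(l+j)$ to the function $r'\mapsto z_o(r',l)^*z_o(r',j)$. It shows that requiring $r'\supseteq S$ changes $F$ by a kernel of column norm at most $M^4\sqrt{2/q}$. In the same way, requiring $r\supseteq S$ then changes it by a kernel with this bound on the row norm.

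(b) \emph{We may take $r,r'$ from one random chamber containing $o$ and $S$.} Fix $o,l,i,j$ and apply \eqref{eq exp} with $\tau=\{o,S\}$ to each half of \eqref{eq word}. The covariance of the two averages over the high vertices of the chamber has norm at most $6\lambda^2M^4$.

(c) \emph{We may first take $r,r'$ from a random chamber containing $o,i,j$, and then choose a low $l\subseteq r\cap r'$.} This law and the one in (b) are invariant under the stabilizer of $i$ and $j$, and give the dimensions the same distribution. For fixed dimensions, the triples with $l\cap(i+j)=0$ form one orbit of probability at least $1-1/(q-1)$ under both laws. So the values of $F$ change by at most $4M^4/(q-1)$.

Now consider the kernel $\av(z^*(z\bullet z^*)z)$ on $X^\star$. Since $z$ has degree $4$, its value at a pair $(i,j)$ with $i$ low only involves high $r,r'$ and low $l,j$. This value is therefore $6^{-3}$ times the average of \eqref{eq word} under the law (c). By Lemma \ref{lemma expander}, the results of the previous subsections apply to $X^\star$. There we have $z\approx Z$, and hence $\av(z^*(z\bullet z^*)z)\approx(Z^*Z)^2$. We conclude that on $X^\star$
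\[g(o,i)^*g(o,j)\approx6\cdot1_{\{\sect(i)=\sect(o)+1\}}\,(Z^*Z)^2(C;i,j).\]
Taking $\E[\,\cdot\mid i,j]$ maps chamber kernels on $X^\star$ to kernels on $X$. It is contractive for $\nu$, by convexity and because functions $h,k$ and local systems on $X$ can be pulled back to $X^\star$. The type of $o$ is independent of $(C,i,j)$, so we obtain $g^*\bullet g\approx\av((Z^*Z)^2)\approx(Z^*Z)^2$.
\end{proof}

\section{Semiprojective $C^*$-algebras from buildings}\label{section main}

\subsection{The main result}

\begin{definition}\label{def A}
Let $X$ be an $(n,q)$-complex with $6\mid n$, and let $\sigma$ be a local system on $X$ of finite dimension $d_\sigma$. Let $L\in\mathbb{N}$ and $\epsilon=2^{-L}$. For a $B$-valued kernel $z$ of degree $1$ and a $B\otimes\M_{d_\sigma}$-valued kernel $u$ put
\begin{gather*}
R_1=z\bullet(z^*\bullet z)-z,\qquad R_2=z^*\bullet z-z\bullet z^*,\qquad R_3=u\bullet(u^*\bullet u)-u,\\
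R_4=u^*\bullet u-(z^*\bullet z)\otimes1,\qquad R_5=u\bullet u^*-(z^*\bullet z)\otimes\sigma.
\end{gather*}
The variables of $\cR$ are the entries of $z$, of $u$ and of auxiliary kernels $a_{\alpha,k}$ for $1\leq\alpha\leq5$ and $-L\leq k\leq L$. Its inequalities are
\begin{gather}
|y|_\row\leq6,\qquad|y|_\col\leq6,\qquad|y|_\infty\leq50\qquad\text{for }y=z,u,\label{eq size}\\
|a_{\alpha,k}|_\col\leq2^k\epsilon,\qquad|R_\alpha-a_{\alpha,k}|_\row\leq2^{-k}\epsilon.\label{eq error}
\end{gather}
We write $A_L(X,\sigma)=A(\cR)$.
\end{definition}

So $z$ is approximately a normal partial isometry, and $u$ approximately identifies a multiple of its support with the twist of this support by $\sigma$.

\begin{theorem}\label{thm main}
For every sufficiently large $L$ there is $N$ such that $A_L(X,\sigma)$ is semiprojective for all $X$ and $\sigma$ as in Definition \ref{def A} with $n,q\geq N$.
\end{theorem}

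\begin{proof}
Take any sequence of such pairs $(X_m,\sigma_m)$ with $n_m,q_m\to\infty$. Let $B_m\subseteq A_L(X_m,\sigma_m)$ be generated by the variables of $\cR$. It suffices to construct the path required in Proposition \ref{prop room} for all large $m$, provided that $L$ exceeds an absolute constant. The path combines two motions. A rotation into additional dimensions improves \eqref{eq size}, and a motion towards an exact solution improves \eqref{eq error}. Below, $C$ denotes absolute constants and $\eta=L\epsilon$, which is small for large $L$.

\emph{Step 1: We have $\nu(R_\alpha)\leq C\eta$.} Fix $\alpha$ and write $a_k=a_{\alpha,k}$ and $b_k=R_\alpha-a_k$. Then
\[R_\alpha=a_{-L}+b_L+\sum_{k=-L}^{L-1}(a_{k+1}-a_k).\]
Since $a_{k+1}-a_k=b_k-b_{k+1}$, \eqref{eq rc} and \eqref{eq error} give $\nu(a_{k+1}-a_k)\leq3\epsilon$. We also have $|a_{-L}|_\col\leq\epsilon^2$ and $|a_{-L}|_\row\leq|R_\alpha|_\infty+1\leq C$. Thus $\nu(a_{-L})\leq C\epsilon$, and similarly $\nu(b_L)\leq C\epsilon$.

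\emph{Step 2: An exact solution in $\fA$.} We have $\nu(z),\nu(u)\leq6$. The element $x=[z]^*[z]$ satisfies $\nu(x^2-x)\leq C\eta$. So
\[e=\tfrac12\big(1+(2x-1)(1+4(x^2-x))^{-1/2}\big)\]
is a self-adjoint idempotent of degree $0$ in $\fA$ which commutes with $x$ and satisfies $\nu(e-x)\leq C\eta$. Here and below, inverses and inverse square roots of elements close to an idempotent are taken in its corner, using power series. Write $T_1$ for tensoring with the trivial local system of dimension $d_\sigma$. By Step 1, $z'=e[z]e$ and $u'=T_\sigma(e)[u]T_1(e)$ are within $C\eta$ of $[z]$ and $[u]$. The same then holds for $\hat z=z'(z'^*z')^{-1/2}$ and $\hat u=u'(u'^*u')^{-1/2}$. The element $\hat z$ has degree $1$, and
\begin{equation}\label{eq exact}
\hat z^*\hat z=\hat z\hat z^*=e,\qquad\hat u^*\hat u=T_1(e),\qquad\hat u\hat u^*=T_\sigma(e).
\end{equation}
For the range projections, note that $e-\hat z\hat z^*$ and $T_\sigma(e)-\hat u\hat u^*$ are idempotents of norm less than $1$.

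\emph{Step 3: A second copy of $e$.} Approximate $(1-\delta)\hat z^4$ by a kernel of degree $4$ and apply Lemma \ref{lemma cut}. This gives $Z\in\cA$ of degree $4$ with $\|Z\|\leq1$ and with $[Z^*Z]^2$ as close to $e$ as we wish. Let $g$ be as in Proposition \ref{prop link}. We now work over $\M_{1+d_m}(B_m)$, with $B_m$ in the upper left corner and $g$ in the first column below it. Put $x'=e[g]^*[g]e$ and
\[\hat g=[g]\,x'^{-1/2}\hat z.\]
Then $\hat g$ has degree $0$, $\hat g^*\hat g=e$, $\hat ge=\hat g$ and $e\hat g=0$.

We have $e=b_1[z]$ for $b_1=(exe)^{-1}[z]^*$, and $\hat g^*=b_2[g^*]$ for $b_2=\hat z^*x'^{-1/2}$. Here $eb_i=b_i$, the spectral radius of $b_1b_1^*=(exe)^{-1}$ is at most $1+C\eta$, and that of $b_2b_2^*$ can be made less than $(6/5)^2$. Recall that $|z|_\col\leq6$ and $|g^*|_\col\leq5/2$. It follows that there is $\beta=1+C\eta$ with this property:
\begin{equation}\label{eq bounded}
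\text{if }c=ce\text{ and }c^*c=e,\text{ then }c\text{ is }6\beta\text{-bounded and }c\hat g^*\text{ is }3\text{-bounded.}
\end{equation}
Indeed, $(cb_i)^*(cb_i)=b_i^*b_i$. The same statement holds with $e$ and $\hat g$ replaced by their images under $T_1$ or $T_\sigma$.

\emph{Step 4: The path.} We treat $y=z$ and $y=u$ together. Let $(T,T')=(\id,\id)$ for $y=z$, and $(T,T')=(T_\sigma,T_1)$ for $y=u$. Put
\[\hat y_{11}=\hat y,\qquad\hat y_{21}=T(\hat g)\hat y,\qquad\hat y_{12}=\hat yT'(\hat g)^*,\qquad\hat y_{22}=T(\hat g)\hat yT'(\hat g)^*.\]
These are the four products $p_1^*p_2$ with $p_1\in\{T(e),T(\hat g)^*\}$ and $p_2\in\{\hat y,\hat yT'(\hat g)^*\}$. Let $\gamma_1=6\beta$ and $\gamma_2=3$. By \eqref{eq bounded} and Proposition \ref{prop rep}, there are kernels $y_{ij}$ with
\[\nu([y_{ij}]-\hat y_{ij})\leq\eta^2,\qquad|y_{ij}|_\row\leq\gamma_i,\qquad|y_{ij}|_\col\leq\gamma_j,\qquad|y_{ij}|_\infty\leq\gamma_i\gamma_j.\]
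After cutting down, $y_{ij}$ lies in the block $(i,j)$ of $\M_{1+d_m}$ and $z_{ij}$ has degree $1$. For a constant $\kappa>0$ to be chosen, define
\[y(t)=y+t(y_{21}+y_{12})+t^2(y_{22}-y)+\kappa t^2(y_{11}-y).\]

Let $R$ be one of the $R_\alpha$, regarded as a polynomial in the pair $\mathbf y=(z,u)$. Expanding in $t$ gives
\begin{equation}\label{eq taylor}
R(\mathbf y(t))=(1-\kappa t^2)R(\mathbf y)+tR'+t^2R''+\kappa t^2R'''+O(t^3).
\end{equation}
Here $R'$ and $R''$ are the coefficients for $\kappa=0$, and $R'''=R(\mathbf y)+DR(\mathbf y)(\mathbf y_{11}-\mathbf y)$, where $DR$ is the derivative. The kernel $R'$ is off-diagonal. We claim that
\begin{equation}\label{eq coefficients}
\nu(R')\leq C\eta,\qquad\nu(R'')\leq C\eta,\qquad\nu(R''')\leq C\eta^2.
\end{equation}
The last estimate is Taylor's formula for $R(\hat{\mathbf y})=0$. For the other two, let $W_t=\sqrt{1-t^2}\,e+t\hat g$, so that $W_t^*W_t=e$. The elements
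\[T(W_t)\,\hat y\,T'(W_t)^*=\hat y+t(\hat y_{21}+\hat y_{12})+t^2(\hat y_{22}-\hat y)+O(t^3)\]
are partial isometries which satisfy \eqref{eq exact} with $W_tW_t^*$ in place of $e$. So $R$ vanishes on them. Hence $[R']$ and $[R'']$ are fixed polynomial expressions in $[y]$ and $[y_{ij}]$ which vanish at $\hat y$ and $\hat y_{ij}$. All these elements have norm at most $C$, and \eqref{eq coefficients} follows.

Now fix $m$ so large that \eqref{eq coefficients} holds at the index $m$, with a larger $C$. For each $k$, apply Lemma \ref{lemma split} with $c=2^k$ to write $R'=a'+b'$, $R''=a''+b''$ and $R'''=a'''+b'''$. Taking odd parts under conjugation by $1\oplus(-1)$, we may assume that $a'$ and $b'$ are off-diagonal. Set
\[a_{\alpha,k}(t)=(1-\kappa t^2)a_{\alpha,k}+ta'+t^2a''+\kappa t^2a'''.\]

\emph{Step 5: The inequalities become strict.} Each of the norms $|\cdot|_\row$, $|\cdot|_\col$ and $|\cdot|_\infty$ is a maximum of operator norms. For a $2\times2$ block kernel it is therefore bounded by the norm of the scalar matrix formed by the norms of the blocks. For $\mu_{11}>0$,
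\begin{equation}\label{eq block}
\left\|\begin{pmatrix}\mu_{11}&t\mu_{12}\\t\mu_{21}&t^2\mu_{22}\end{pmatrix}\right\|=\mu_{11}+t^2\,\frac{\mu_{12}^2+\mu_{21}^2}{2\mu_{11}}+O(t^4).
\end{equation}
Since $\eta=L\epsilon$, this and \eqref{eq coefficients} yield an absolute constant $C_0$ with
\[2^{-k}|a_{\alpha,k}(t)|_\col\leq\epsilon+t^2\epsilon\big(-\kappa+C_0L^2+\kappa C_0L^2\epsilon\big)+O(t^3).\]
By \eqref{eq taylor}, the same bound holds for $2^k|R_\alpha(\mathbf y(t))-a_{\alpha,k}(t)|_\row$. From \eqref{eq block} we also get
\begin{align*}
|y(t)|_\row,\ |y(t)|_\col&\leq6+t^2\Big(-6+6\kappa(\beta-1)+\frac{36\beta^2+9}{12}\Big)+O(t^4),\\
|y(t)|_\infty&\leq50+t^2\Big(-50+\kappa(36\beta^2-50)+\frac{(18\beta)^2}{50}\Big)+O(t^4).
\end{align*}
Choose $\kappa=4C_0L^2$. Since $\beta-1=CL2^{-L}$, all sufficiently large $L$ satisfy $C_0L^2\epsilon\leq\frac12$, $\beta\leq\frac{11}{10}$ and $\kappa(\beta-1)\leq\frac1{10}$. Then all three coefficients of $t^2$ are negative. So we have a strict solution for all small $t>0$, and Proposition \ref{prop room} applies.
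\end{proof}

\subsection{Applications}\label{section applications}

Fix $L$ as in Theorem \ref{thm main} with $\epsilon\leq10^{-4}$. Fix a complex $X$ as in Proposition \ref{prop lattice} with $6\mid n$, and with $n,q$ so large that the theorem applies and $50^3\lambda^2\leq10^{-4}$. Let $G$ be the closure of $\Gamma=\pi_1(X)$ in $SU(n)$. This is an infinite compact group. Its irreducible representations $\rho_0=1,\rho_1,\rho_2,\dots$ remain irreducible and pairwise inequivalent on $\Gamma$. We regard them as local systems on $X$.

\subsubsection{Kazhdan type projections}

For a $B$-valued kernel $y$ and a finite-dimensional local system $\rho$, the formula
\[(\Lambda_\rho(y)f)(v)=\E[(y\otimes\rho)(v,w)f(w)\mid v]\]
defines an operator on vector-valued functions on the vertices, that is, a matrix over $B$. We have $\Lambda_\rho(y^*)=\Lambda_\rho(y)^*$, and Jensen's inequality gives $\|\Lambda_\rho(y)\|\leq\min(|y|_\row,|y|_\col)$.

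\begin{lemma}\label{lemma proj}
For every $\rho$ there is a projection $p_\rho$ over $A_L(X,\sigma)$ which is a spectral projection of $\Lambda_\rho(z)^*\Lambda_\rho(z)$ and lies within $10^{-2}$ of it. We have $p_{\rho\oplus\rho'}=p_\rho\oplus p_{\rho'}$. In any quotient, $p_\rho$ vanishes if and only if $p_{\sigma\otimes\rho}$ does.
\end{lemma}

\begin{proof}
For kernels $y,y'$, the number $\langle\Lambda_\rho(y^*\bullet y')f',f\rangle$ is the expected inner product of the averages of $(y'\otimes\rho)(l,w)f'(w)$ and $(y\otimes\rho)(l,w)f(w)$ over $w\in C$. Applying \eqref{eq exp} with $\tau=\{l\}$ to both averages gives
\[\|\Lambda_\rho(y^*\bullet y')-\Lambda_\rho(y)^*\Lambda_\rho(y')\|\leq\lambda^2|y|_\infty|y'|_\infty.\]
By \eqref{eq error} with $k=0$, we have $\|\Lambda_\rho(R_\alpha)\|\leq2\epsilon$. So $V=\Lambda_\rho(z)$ satisfies $\|VV^*V-V\|\leq4\cdot10^{-4}$. Hence $V^*V$ is within $10^{-3}$ of its spectral projection $p_\rho$ for $(\frac12,\infty)$. For $U=\Lambda_\rho(u)$, the bounds for $R_4$ and $R_5$ show that $U^*U$ and $UU^*$ are within $10^{-2}$ of $p_\rho\otimes1$ and $p_{\sigma\otimes\rho}$. Since $U^*U$ and $UU^*$ have the same norm in every quotient, the last claim follows.
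\end{proof}

Let $\pi$ be a unitary representation of $\Gamma$. Define $z_\pi(v,w)=6\pi(v,w)$ if $\sect(v)=\sect(w)+1$, and $e_\pi(v,w)=6\pi(v,w)$ if $\sect(v)=\sect(w)$. All other values are zero. Then
\[z_\pi^*\bullet z_\pi=z_\pi\bullet z_\pi^*=e_\pi\bullet e_\pi=e_\pi,\qquad z_\pi\bullet e_\pi=z_\pi.\]
Assume that a unitary $W$ satisfies $W(\pi\otimes1)W^*=\pi\otimes\sigma$. Then $z=z_\pi$, $u=W(e_\pi\otimes1)$ and $a_{\alpha,k}=0$ solve $\cR$, with all $R_\alpha=0$. We call this the solution associated with $\pi$.

\begin{lemma}\label{lemma detect}
Let $\pi$ and $\rho$ be finite-dimensional unitary representations of $\Gamma$. Then $\Lambda_\rho(z_\pi)$ fixes every flat function for $\pi\otimes\rho$. If $\pi\otimes\rho$ has no non-zero invariant vector, then $\|\Lambda_\rho(z_\pi)\|\leq12\lambda^2$.
\end{lemma}

\begin{proof}
The first claim is immediate. Put $\omega=\pi\otimes\rho$ and $(Pf)(v)=\E[\omega(v,w)f(w)\mid v]$. Let $f$ be a unit eigenvector of the self-adjoint operator $P$, with eigenvalue $\mu$. The function $F(C,v)=\frac1n\sum_{w\in C}\omega(v,w)f(w)$ satisfies $\E\|F\|^2=\mu$ and $\E[F\mid v]=\mu f(v)$. In particular $\mu\geq0$. Apply \eqref{eq exp} with $\tau=\{v\}$ to $w\mapsto\omega(v,w)f(w)-f(v)$. This gives
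\[\mu-\mu^2\leq\lambda^2\,\E\|\omega(v,w)f(w)-f(v)\|^2=2\lambda^2(1-\mu).\]
So either $f$ is flat or $\mu\leq2\lambda^2$. Finally, $\Lambda_\rho(z_\pi)=6\sum_kE_{k+1}PE_k$, where $E_k$ is the projection onto the functions supported in sector $k$.
\end{proof}

\subsubsection{The local lifting property}

\begin{theorem}\label{thm llp}
There is a unital, finitely generated, semiprojective $C^*$-algebra $A$ which fails the local lifting property and for which $\operatorname{Ext}(A)$ is not a group.
\end{theorem}

\begin{proof}
Let $\sigma$ be the standard representation of $G\subseteq SU(n)$. Let $A$ be the quotient of $A_L(X,\sigma)$ by the ideal generated by $p_{\rho_0}$. It is semiprojective by Theorem \ref{thm main} and Lemma \ref{lemma quotient}(2). Every $\rho_j$ occurs in a tensor power of $\sigma$, because $\sigma$ is faithful and $\overline\sigma\subseteq\sigma^{\otimes(n-1)}$. By Lemma \ref{lemma proj}, all $p_{\rho_j}$ vanish over $A$. Consequently,
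\begin{equation}\label{eq half}
\|\Lambda_{\rho_j}(z)\|\leq\tfrac1{10}\quad\text{over }A,\text{ for all }j.
\end{equation}

Let $\pi$ be the left regular representation of $G$, restricted to $\Gamma$. By Fell's absorption principle, $\pi\otimes1\cong\pi\otimes\sigma$. We represent $A_L(X,\sigma)$ on $\mathcal H=L^2(G)\oplus\ell^2$. On the first summand we use the solution associated with $\pi$, and for the $s_k$ we use isometries of $\mathcal H$ with orthogonal ranges in $\ell^2$. By the Peter--Weyl theorem and Lemma \ref{lemma detect}, only the constant functions on $G$ contribute to the image of $p_{\rho_0}$. So this image has finite rank, and we obtain a unital $^*$-homomorphism $\varphi$ from $A$ to the Calkin algebra of $\mathcal H$.

Suppose that $\varphi$ has a u.c.p.\ lift $\Phi$ on the finite-dimensional operator system generated by the values of $z$. Then the finitely many operators $\Phi(z(v,w))-z_\pi(v,w)$ are compact. Choose subspaces $\mathcal H_j\subseteq L^2(G)$ on which $G$ acts by $\overline{\rho_j}$. They are pairwise orthogonal, so the restrictions of these compact operators to $\mathcal H_j$ tend to zero in norm. Let $f_j$ be a flat function of norm $1$ for $\overline{\rho_j}\otimes\rho_j$, whose first tensor factor is realized on $\mathcal H_j$. Then $\Lambda_{\rho_j}(z_\pi)f_j=f_j$, and therefore
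\[\|\Lambda_{\rho_j}(\Phi\circ z)f_j-f_j\|\to0.\]
Since $\Phi$ is completely contractive, this contradicts \eqref{eq half}. So $\varphi$ has no local u.c.p.\ lift, which proves both assertions.
\end{proof}

\subsubsection{$K$-theory}

\begin{theorem}\label{thm K}
There is a unital, finitely generated, semiprojective $C^*$-algebra whose $K_0$-group contains a free abelian group of infinite rank.
\end{theorem}

\begin{proof}
Take $A=A_L(X,1)$, with $\sigma$ trivial of dimension $1$. Let $t_0,t_1,\dots$ be the generators of $\mathcal O_\infty$. For each $j$, embed $\M_{\dim\rho_j}$ into $\mathcal O_\infty$ by means of the matrix units $t_0t_at_b^*t_0^*$. The solution associated with $\overline{\rho_j}$, together with $s_k\mapsto t_k$, defines a $^*$-homomorphism $\varphi_j\colon A\to\mathcal O_\infty$. The projection $\varphi_j(p_{\rho_i})$ lies in a matrix algebra over $\M_{\dim\rho_j}$, and its class in $K_0(\mathcal O_\infty)=\Z$ is its rank. By Lemma \ref{lemma detect} and Schur's lemma,
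\begin{equation}\label{eq independent}
\varphi_j(p_{\rho_i})\neq0\quad\Longleftrightarrow\quad i=j.
\end{equation}
Hence the classes $[p_{\rho_i}]\in K_0(A)$ are linearly independent.
\end{proof}

\subsubsection{Blackadar's conjecture on $\ell$-open $C^*$-algebras}

\begin{theorem}\label{thm open}
There is a unital, finitely generated $C^*$-algebra which is $\ell$-open but not weakly semiprojective. In particular, it is not semiprojective.
\end{theorem}

\begin{proof}
Let $I$ be the ideal of $A=A_L(X,1)$ generated by all $p_{\rho_j}$. By \eqref{eq independent}, no finite set of these projections generates $I$. Parts (1) and (3) of Lemma \ref{lemma quotient} show that $A/I$ has the required properties.
\end{proof}

\end{document}
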